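\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title[Pressure and dimension of planar repellers]{The Pressure Function and the Dimension of\\ Non-conformal Repellers in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a repeller of a $C^{1+\gamma}$ map of a surface. The products of the inverse Jacobian matrices define a pressure function, whose zero $s_0$ is known to bound the dimension of $\Lambda$ from above. We prove that the Hausdorff and box dimensions of $\Lambda$ equal $s_0$, and are approximated by dimensions of ergodic measures, unless the strong direction at some periodic point belongs to a continuous invariant field of one or two lines. No domination, bunching or transversality condition is assumed. In particular the formula holds for generic repellers. We also show that a Weierstrass-type function with a $C^{1+\gamma}$ kernel is either $C^1$ or has a graph of the expected Hausdorff dimension.
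\end{abstract}

\maketitle

\section{\bf Introduction}

Let $f$ be a $C^{1+\gamma}$ map, $0<\gamma\le1$, from an open subset of a smooth Riemannian surface into that surface. An infinite compact set $\Lambda$ with $f(\Lambda)=\Lambda$ is called a {\it repeller} if $f|_\Lambda$ is topologically mixing, $\|Df(x)^{-1}\|<1$ on $\Lambda$, and $\Lambda=\{x\in U: f^nx\in U\text{ for all }n\ge0\}$ for some open set $U\supset\Lambda$. For $x\in\Lambda$ put
$$
M(x)=Df(x)^{-1},\qquad M_n(x)=M(x)M(fx)\cdots M(f^{n-1}x).
$$
Let $\varphi^s(M)=\|M\|^s$ for $0\le s\le1$, and $\varphi^s(M)=\|M\|^{2-s}|\det M|^{s-1}$ for $1\le s\le2$. The {\it pressure function} is
\begin{equation}\label{P}
P(s)=\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\log\sup_Z\sum_{x\in Z}\varphi^s(M_n(x)),
\end{equation}
where $Z$ runs over the $(n,\delta)$-separated subsets of $\Lambda$. It has a unique zero $s_0\in(0,2]$. All logarithms in this paper are to base $2$.

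After coding by a Markov partition, \eqref{P} is the pressure function for products of matrices studied by Feng and Lau \cite{FL} in the non-negative case, with an extra scalar weight when $s>1$. They used it to compute dimensions in the symbolic space, where every cylinder is a ball. The corresponding question in the plane is whether
\begin{equation}\label{main}
\dim_H\Lambda=s_0 .
\end{equation}
For conformal maps this is the Bowen--Ruelle formula \cite{R}. The non-conformal problem goes back to Falconer \cite{F2}. The upper bound holds in full generality, for the Hausdorff dimension by \cite{Z,BCH} and for the upper box dimension by Feng and Simon \cite{FS1}. Equality can fail, as it does for the carpets of \cite{M}.

For affine maps, \eqref{main} was proved for typical translations in \cite{F1} and for an open class in \cite{HL}. B\'ar\'any, Hochman and Rapaport \cite{BHR} then proved it for all separated, strongly irreducible planar systems. For nonlinear maps, the results we know of concern an open class of repellers of dimension below one \cite{L}, almost all members of families satisfying a transversality condition \cite{FS2,BK}, and graphs of Weierstrass-type functions \cite{BBR,S,RS}.

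A related question, raised by Gatzouras and Peres \cite{GP}, is whether the dimension of a repeller is carried by ergodic measures. Das and Simmons \cite{DS} showed that in dimension three it can exceed the supremum of their dimensions, and asked what happens in dimension two.

We answer both questions for all planar repellers outside one explicit class. Call a point $p$ of period $n$ {\it simple} if the eigenvalues of $Df^n(p)$ have different moduli. Let $E(p)$ be the eigenline of the larger one and $F(p)$ that of the smaller one. We say that $\Lambda$ is {\it degenerate} if there is a continuous field $\cL$ on $\Lambda$, either of single tangent lines or of unordered pairs of distinct tangent lines, such that
\begin{itemize}
\item $Df(x)\cL(x)=\cL(fx)$ for all $x\in\Lambda$;
\item $E(p)\in\cL(p)$ for some simple periodic point $p$.
\end{itemize}
Carpets are degenerate. For a measure $\mu$, write $\dim_H\mu$ for the infimum of the Hausdorff dimensions of sets of positive measure.

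\begin{thm}\label{thm1}
Let $\Lambda$ be a non-degenerate repeller of a $C^{1+\gamma}$ map of a surface. Then
$$
\dim_H\Lambda=\dim_B\Lambda=\sup_\mu\dim_H\mu=s_0,
$$
where $\mu$ runs over the ergodic invariant probability measures on $\Lambda$.
\end{thm}

A repeller persists under small $C^1$ perturbations of $f$, and degeneracy can be destroyed by such perturbations in any smoothness class.

\begin{thm}\label{thm2}
Let $2\le r\le\infty$ and let $\Lambda$ be a repeller of a $C^r$ map $f$ of a surface. For a residual set of maps in a $C^r$ neighbourhood of $f$, the continuation of $\Lambda$ satisfies the conclusion of Theorem \ref{thm1}.
\end{thm}

As an application, we obtain the following dichotomy. Ren and Shen \cite{RS} proved it for real analytic $\psi$.

\begin{thm}\label{thm3}
Let $b\ge2$ be an integer, $1/b<\beta<1$, and let $\psi$ be a $1$-periodic $C^{1+\gamma}$ function. Then either $W(x)=\sum_{n\ge0}\beta^n\psi(b^nx)$ is $C^1$, or its graph has Hausdorff dimension $2+\log\beta/\log b$.
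\end{thm}

The general plan comes from \cite{BHR}. The projections of a Bernoulli measure along strong directions form a self-similar family, and Hochman's inverse theorem \cite{H} forces their entropy to grow. Nonlinear projections of this kind were used in \cite{RS}. Those arguments need a quantitative separation of the projected cylinders, which is not available for a general smooth map. Our main observation is that one can do without it. The infimum of the entropy over all projections is superadditive, and it is nearly attained by two transverse projections at once. These two together determine the point, so one of them must separate many cylinders.

The reduction to positive matrices follows Katok's horseshoe construction \cite{KM}, as adapted to repellers in \cite{CPZ} and to self-affine sets in \cite{MS}. The use of a homoclinic orbit is modelled on the twisting condition of \cite{BV}.

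The paper is arranged as follows. Section 2 treats systems of contractions with positive Jacobian matrices. In Section 3 we find such systems inside a general repeller and prove Theorem \ref{thm1}. Section 4 contains the proofs of Theorems \ref{thm2} and \ref{thm3}, two examples and some open questions.

\section{\bf Positive matrices}

Let $B\subset\R^2$ be a closed disc with centre $z_0$. A {\it positive system} with parameters $0<b_0\le b_1\le b_2$ is a family $g_1,\dots,g_N$, $N\ge2$, of $C^{1+\gamma}$ diffeomorphisms, each from a neighbourhood of $B$ onto its image, such that:

\smallskip
(P1) the sets $g_i(B)$ are pairwise disjoint and lie in the interior of $B$;

(P2) $\|Dg_i(z)^{-1}\|\le2^{b_2}$ for $z\in B$;

(P3) for each $i$, one of $\pm Dg_i$ has all its entries in $[2^{-b_1},2^{-b_0-1}]$ on $B$.
\smallskip

\noindent The $g_i$ are then contractions. Let $K$ be the attractor; each point of $K$ has a unique coding in $\{1,\dots,N\}^{\mathbb N}$. For a word $w$ of length $n=|w|$ put $g_w=g_{w_1}\circ\cdots\circ g_{w_n}$. With $\one^t=(1,1)$, write $[A]=\one^tA\one$ and $r_w=|[Dg_w(z_0)]|$. By (P3),
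\begin{equation}\label{rw}
2^{(1-b_1)|w|}\le r_w\le2^{1-b_0|w|}.
\end{equation}
For each word $v$ we define a nonlinear projection of $B$ to $\R$ by
$$
\pi_v(z)=\frac{\one^t(g_v(z)-g_v(z_0))}{[Dg_v(z_0)]}.
$$
These satisfy the exact relation
\begin{equation}\label{rel}
\pi_v\circ g_w=c(v,w)+\lambda(v,w)\,\pi_{vw},
\end{equation}
where $c(v,w)=\pi_v(g_wz_0)$ and
$$
\lambda(v,w)=\frac{[Dg_{vw}(z_0)]}{[Dg_v(z_0)]}=D\pi_v(g_wz_0)\,Dg_w(z_0)\one .
$$
For a left-infinite word $\omega$, Lemma \ref{dist} below shows that $D\pi_{\omega_{-n}\cdots\omega_{-1}}(z)$ converges uniformly to a positive row vector $\xi_\omega(z)$. The lines $E_\omega(z)=\ker\xi_\omega(z)$ are continuous in $(\omega,z)$, and
\begin{equation}\label{Eeq}
E_{\omega w}(z)=Dg_w(z)^{-1}E_\omega(g_wz).
\end{equation}
We call the system {\it twisted} if $E_\omega(z)\ne E_{\omega'}(z)$ for some $\omega,\omega'$ and some $z\in K$. Put $\sigma=\min\{1,(\log N)/b_1\}$.

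\begin{thm}\label{pos}
Suppose that the positive system is twisted, and let
$$
d<\frac1{b_2}\Big(\log N+\sigma(b_2-b_1)\frac{b_0}{b_1}\Big).
$$
Then for some $k$ there is an ergodic stationary sequence of random words of length $k$ such that the law $\nu$ of the point coded by their concatenation satisfies $\nu(B(x,r))=O(r^d)$ uniformly for $x\in K$.
\end{thm}

In this section $a\approx b$ means that $a/b$ lies between two positive constants. These constants, and those in $O(\cdot)$, depend only on the system unless we say otherwise. We start with three geometric lemmas. The first does not use positivity.

\begin{lemma}\label{sep}
There is $r_0>0$ such that two points of $K$ at distance less than $r_02^{-b_2n}$ have codings with the same first $n$ letters.
\end{lemma}

\begin{proof}
Choose $r_0$ so that $B(x,r_0)\subset g_i(B)$ whenever $x\in g_i(K)$. Two points of $K$ at distance less than $r_0$ have the same first letter $i$, and the segment joining them lies in $g_i(B)$. By (P2), $g_i^{-1}$ multiplies their distance by at most $2^{b_2}$. Now use induction.
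\end{proof}

\begin{lemma}\label{dist}
There is $0<\tau<1$ such that, for all words and all $z,z'\in B$:

{\rm (i)} the entries of $D\pi_v(z)$ are positive and $\approx1$, and corresponding entries of $D\pi_v(z)$ and $D\pi_v(z')$ have ratio $1+O(|z-z'|^\gamma)$;

{\rm (ii)} corresponding entries of $D\pi_{vw}(z)$ and $D\pi_{v'w}(z)$ have ratio $1+O(\tau^{|w|})$; in particular $|\pi_{vw}-\pi_{v'w}|=O(\tau^{|w|})$ on $B$;

{\rm (iii)} $|\lambda(v,w)|\approx r_w$, $r_{vw}\approx r_vr_w$, and $\lambda(vu,w)/\lambda(v'u,w)=1+O(\tau^{|u|})$.
\end{lemma}

\begin{proof}
Part (i) is the argument of \cite[Lemmas 2.1, 2.2]{FL}. In the products $Dg_v(z)$ and $Dg_v(z')$, the $j$-th factors from the right have entries with ratios $1+O(2^{-b_0\gamma j}|z-z'|^\gamma)$. By positivity the entries of the products have ratios $1+O(|z-z'|^\gamma)$. The two entries of $D\pi_v(z_0)$ have sum $1$, and they are comparable by (P3) for the last factor.

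For (ii), write $w=w'w''$ with $|w'|=\lfloor|w|/2\rfloor$, and let $y_0=g_{w''}z_0$. Up to scalars, $D\pi_{vw'}(y_0)$ and $D\pi_{v'w'}(y_0)$ are two positive row vectors multiplied by the same matrix $Dg_{w'}(y_0)$. By Birkhoff's contraction of the Hilbert metric, they are proportional up to entrywise factors $1+O(\tau^{|w|})$. By (i), after increasing $\tau$, this holds at every point $g_{w''}z$, with the same constant of proportionality. Multiply on the right by $Dg_{w''}(z)$. We find that $D\pi_{vw}(z)$ and $D\pi_{v'w}(z)$ are proportional up to such factors, with a constant independent of $z$. At $z_0$ both vectors have sum $1$, so the constant is $1+O(\tau^{|w|})$.

Part (iii) follows from (i), (ii) and the two expressions for $\lambda(v,w)$.
\end{proof}

\begin{lemma}\label{two}
If the system is twisted, there are words $t,t'$ and a constant $c>0$ such that, for every word $v$ and all $z,z'\in B$,
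$$
|\pi_{vt}(z)-\pi_{vt}(z')|+|\pi_{vt'}(z)-\pi_{vt'}(z')|\ge c|z-z'| .
$$
\end{lemma}

\begin{proof}
Choose $z_1\in K$ and $\omega,\omega'$ so that the matrix $J$ with rows $\xi_\omega(z_1),\xi_{\omega'}(z_1)$ is invertible. Put $\rho=\|J^{-1}\|^{-1}/2$. By Lemma \ref{dist}, there are suffixes $t_0,t_0'$ of $\omega,\omega'$ and a convex neighbourhood $G$ of $z_1$ on which the Jacobian of $(\pi_{vt_0},\pi_{vt_0'})$ is within $\rho$ of $J$ for every $v$. This map multiplies distances in $G$ by at least $\rho$. Choose $u$ with $g_u(B)\subset G$, and put $t=t_0u$, $t'=t_0'u$. Since $g_u$ is bi-Lipschitz on $B$, the lemma follows from \eqref{rel} and Lemma \ref{dist}(iii).
\end{proof}

We turn to entropy. For a bounded real random variable $Y$ write $Y_n=\lfloor2^nY\rfloor$, and let $H$ denote Shannon entropy. We use the following standard facts without comment. For $k\le n$ and any random variable $Z$, the quantity $H(Y_n\mid Y_k,Z)$ changes by $O(1)$ if $Y$ is perturbed by $O(2^{-n})$, or translated by a function of $Z$. Multiplying $Y$ by a number of modulus $\approx2^{-j}$ shifts the scales by $j$, with an error $O(1)$.

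Let $X$ be the random point of $K$ whose letters are independent and uniformly distributed. Let $\cW_n$ be the set of words $w$ such that $r_w\le2^{-n}$ and no proper prefix of $w$ has this property. Then $r_w\approx2^{-n}$ for $w\in\cW_n$. The coding of $X$ has exactly one prefix $w$ in $\cW_n$, and $X=g_w(X')$, where $X'$ is a copy of $X$ independent of $w$. Define
$$
a_n(v)=H\big(\pi_v(X)_n\big),\qquad a_n=\inf_va_n(v).
$$

\begin{lemma}\label{super}
Let $Y=c+\lambda\pi_v(X)$ with $|\lambda|\approx1$. Then
$$
H(Y_{n+m}\mid Y_n)\ge a_m-O(1)\qquad\text{for all }n,m\ge0 .
$$
Consequently $\alpha=\lim a_n/n$ exists and lies in $[0,1]$.
\end{lemma}

\begin{proof}
Let $w\in\cW_n$ be the prefix of $X$. Given $w$, the variable $Y$ is by \eqref{rel} an affine image of $\pi_{vw}(X')$ with ratio of modulus $\approx2^{-n}$. Hence $H(Y_n\mid w)=O(1)$, and
$$
H(Y_{n+m}\mid Y_n)\ge H(Y_{n+m}\mid w)-O(1)\ge a_m-O(1).
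$$
Thus $a_{n+m}\ge a_n+a_m-O(1)$. Also $a_n\le n+O(1)$.
\end{proof}

We need Hochman's inverse theorem, in the following averaged form.

\begin{pro}[{\cite[Theorem 2.7]{H}}]\label{inv}
For every $\epsilon>0$ and $\ell\ge1$ there is $\delta_1>0$ such that the following holds for all large $m$. Let $S,V$ be independent random variables in $[0,1]$ with $H((S+V)_m)<H(V_m)+\delta_1m$. Then there are $I,J\subset\{0,\dots,m\}$ with $\#(I\cup J)>(1-\epsilon)m$ such that
$$
H(V_{k+\ell}\mid V_k)\ge(1-2\epsilon)\ell\ \ (k\in I),\qquad H(S_{k+\ell}\mid S_k)\le2\epsilon\ell\ \ (k\in J).
$$
\end{pro}

\begin{lemma}\label{conv}
Suppose $\alpha<1$, and fix $R\ge1$ and $\delta>0$. There is $\eta>0$ such that the following holds for every $\epsilon>0$ and all large $m$. If $S\in[0,1)$ is independent of $X$, and $V=\lambda\pi_v(X)$ with $R^{-1}\le|\lambda|\le R$, then
$$
H((S+V)_m)\ge(\alpha-\epsilon)m+\eta\,(H(S_m)-\delta m).
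$$
\end{lemma}

\begin{proof}
Here the constants may depend on $R$. We always have
$$
H((S+V)_m)\ge H(V_m)-O(1)\ge\alpha m-o(m),
$$
and $H(S_m)\le m$. So it suffices to find $\eta$ such that $H((S+V)_m)<(\alpha+\eta)m$ implies $H(S_m)\le\delta m$ for large $m$. A fixed rescaling and a translation change these entropies by $O(1)$, so we may assume $V\in[0,1]$.

Let $\epsilon_1>0$ be small. By Lemma \ref{super}, choose $\ell$ such that $H(V_{k+\ell}\mid V_k)\ge(\alpha-\epsilon_1)\ell$ for all $k$ and all such $V$. Take $\delta_1=\delta_1(\epsilon_1,\ell)$ from Proposition \ref{inv}, and let $\eta=\frac12\min\{\epsilon_1,\delta_1\}$. If $H((S+V)_m)<(\alpha+\eta)m$, the proposition applies and gives $I$ and $J$. For any $Y\in[0,1]$,
$$
H(Y_m)=\frac1\ell\sum_{k=0}^mH(Y_{k+\ell}\mid Y_k)+O(\ell).
$$
For $Y=V$ this gives
$$
(\alpha-\epsilon_1)m+(1-\alpha-\epsilon_1)\#I\le H(V_m)+O(\ell)\le(\alpha+\epsilon_1)m
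$$
when $m$ is large. Hence $\#I\le2\epsilon_1m/(1-\alpha-\epsilon_1)$. For $Y=S$ it gives $H(S_m)\le3\epsilon_1m+\#I+O(\ell)$. This is less than $\delta m$ if $\epsilon_1$ was chosen small enough.
\end{proof}

The next proposition is the main step. It bounds the entropy of all the projections uniformly.

\begin{pro}\label{key}
If the system is twisted, then $\alpha\ge\sigma$.
\end{pro}

\begin{proof}
Suppose that $\alpha<1$ and $\alpha<s:=(\log N)/b_1$. Fix an integer $A>b_2/b_0$. Let $n$ be large and put $L=An$.

\smallskip
{\it Step 1. Two transverse projections of almost minimal entropy.}
Choose a word $v_*$ with $a_L(v_*)\le a_L+1$, and let $t,t'$ be as in Lemma \ref{two}. Conditioning on the first $|t|$ letters of $X$ and using \eqref{rel}, we get
$$
a_L(v_*)\ge N^{-|t|}\sum_{|u|=|t|}a_L(v_*u)-O(1).
$$
Every term of the sum is at least $a_L$. Hence $a_L(v_*t)\le a_L+O(1)$, and likewise for $t'$. Put
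$$
v=v_*t,\qquad v'=v_*t',\qquad Y=\pi_v(X),\qquad Y'=\pi_{v'}(X).
$$
For $0\le i\le j\le L$ we have
$$
H(Y_L)=H(Y_i)+H(Y_j\mid Y_i)+H(Y_L\mid Y_j).
$$
The left side is at most $\alpha L+o(n)$. By Lemma \ref{super}, the first and third terms on the right are at least $\alpha i-o(n)$ and $\alpha(L-j)-o(n)$. Therefore
\begin{equation}\label{up}
H(Y_j\mid Y_i)\le\alpha(j-i)+o(n),
\end{equation}
and the same holds for $Y'$.

\smallskip
{\it Step 2. One of them separates many cylinders.}
Write $X=g_w(X')$ with $w\in\cW_n$. By \eqref{rw}, $|w|\le n/b_0+O(1)$. So by Lemmas \ref{sep} and \ref{two} and the choice of $A$, the pair $(Y_L,Y_L')$ determines $w$. As $w$ is independent of $X'$,
\begin{equation}\label{s2}
H(w)\le H(Y_L,Y'_L\mid X')\le H(Y_n,Y_n')+H(Y_L\mid Y_n,X')+H(Y_L'\mid Y_n',X').
\end{equation}

Fix $0<\theta<1$ with $\tau^{\theta/b_1}\le2^{-(1-\theta)}$. Let $k=\lfloor\theta n\rfloor$, and let $\bar w\in\cW_k$ be the prefix of $X$. Since $|\bar w|\ge k/b_1$, Lemma \ref{dist}(ii) gives $|\pi_{v\bar w}-\pi_{v'\bar w}|=O(2^{k-n})$. By \eqref{rel}, given $\bar w$, the variable $Y'$ is an affine function of $Y$ with bounded slope, up to an error $O(2^{-n})$. Also $H(Y_k\mid\bar w)=O(1)$. Using \eqref{up},
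\begin{align*}
H(Y_n,Y_n')&\le H(\bar w)+H(Y_n\mid\bar w)+O(1)\\
&\le H(\bar w)+H(Y_n\mid Y_k)+O(1)\le H(\bar w)+\alpha(n-k)+o(n).
\end{align*}
On the other hand, $|w|-|\bar w|\ge(n-k)/b_1-O(1)$ by \eqref{rw} and Lemma \ref{dist}(iii). Hence
$$
H(w)-H(\bar w)=H(w\mid\bar w)\ge s(n-k)-O(1).
$$
Put $\Delta=(s-\alpha)(1-\theta)/2>0$. By \eqref{s2}, after exchanging $Y$ and $Y'$ if necessary,
\begin{equation}\label{off}
H(Y_L\mid Y_n,X')\ge\Delta n-o(n).
\end{equation}

\smallskip
{\it Step 3. Growth of entropy.}
Fix a large integer $m$, to be specified below, and let $n\to\infty$ through multiples of $m$. Choose $Q$ with $\tau^Q\le2^{-m}$. Let $Z$ record the last $Q$ letters of $w$, the sign of $\lambda(v,w)$, and $\lfloor2^m\log|\lambda(v,w)|\rfloor$. Since $|\lambda(v,w)|\approx2^{-n}$, the entropy $H(Z)$ is bounded independently of $n$. So \eqref{off} remains true if we also condition on $Z$.

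Fix $j\in\{n,n+m,\dots,L-m\}$, and write $X'=g_u(X'')$ with $u\in\cW_{j-n}$. The variables $w,u,X''$ are independent, and
$$
Y=c(v,wu)+\lambda(v,w)\,\lambda(vw,u)\,\pi_{vwu}(X'').
$$
For each value of $Z$ choose one word $w^*\in\cW_n$ giving that value. By Lemma \ref{dist}(ii) and (iii), replacing $w$ by $w^*$ in the second term changes it by $O(2^{-j-m})$. Thus
\begin{equation}\label{sum}
Y=S+V+O(2^{-j-m}),\qquad S=c(v,wu),\quad V=\lambda(v,w^*u)\,\pi_{vw^*u}(X'').
\end{equation}
Given $(Z,u)$, the variables $S$ and $V$ are independent, and $|\lambda(v,w^*u)|\approx2^{-j}$. The implied constants do not depend on $m$, $n$ or $j$.

Given $(Z,u,S_j)$, the variable $Y_j$ takes $O(1)$ values. Condition on this triple, rescale by $2^j$, and apply Lemma \ref{conv} with $\delta=\Delta/(2A)$. For any fixed $\epsilon>0$ and large $m$ we obtain
\begin{align*}
H(Y_{j+m}\mid Y_j)&\ge H\big((S+V)_{j+m}\mid Z,u,S_j\big)-O(1)\\
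&\ge(\alpha-\epsilon)m+\eta\big(H(S_{j+m}\mid S_j,Z,u)-\delta m\big)-O(1).
\end{align*}
Given $(Z,X')$, the variable $V$ is constant, and $S$ has the same law as it has given $(Z,u)$. So by \eqref{sum},
$$
H(S_{j+m}\mid S_j,Z,u)=H(Y_{j+m}\mid Y_j,Z,X')+O(1).
$$
Substitute this and sum over $j$. By the chain rule and \eqref{off},
\begin{align*}
H(Y_L\mid Y_n)&\ge(\alpha-\epsilon)(L-n)+\eta\big(H(Y_L\mid Y_n,Z,X')-\delta L\big)-O(L/m)\\
&\ge\alpha(L-n)+\big(\eta\Delta/2-\epsilon A-O(A/m)\big)n-o(n).
\end{align*}
The number $\eta$ does not depend on $\epsilon$ or $m$. Choose $\epsilon$ small and then $m$ large, so that the last bracket is positive. This contradicts \eqref{up}.
\end{proof}

To pass from entropy to dimension, we discard at each step the words that project to heavy intervals. The idea is close to the local entropy averages of \cite{HS}.

\begin{proof}[Proof of Theorem \ref{pos}]
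Fix $0<\epsilon<\sigma/4$. Let $k$ be large and put $\ell=\lfloor b_0k\rfloor$. By \eqref{rw} and Lemma \ref{dist}(iii), for all $v$ and all words $w$ of length $k$,
\begin{equation}\label{lam}
2^{-b_1k}\le|\lambda(v,w)|=O(2^{-\ell}).
\end{equation}
Let $w$ be uniformly distributed among these words. By Proposition \ref{key} and \eqref{rel}, $H(c(v,w)_\ell)\ge(\sigma-2\epsilon)\ell$ for every $v$. Call a dyadic interval of length $2^{-\ell}$ {\it light} for $v$ if it contains $c(v,w)$ with probability at most $2^{-(\sigma-3\epsilon)\ell}$. If the light intervals have total probability $q$, then
$$
H(c(v,w)_\ell)\le(\sigma-3\epsilon)\ell+q\ell+O(1),
$$
so $q\ge\epsilon/2$. Let $\mathcal A(v)$ be the set of $w$ for which $c(v,w)$ lies in a light interval. Then $\#\mathcal A(v)\ge\epsilon N^k/2$.

Choose $Q$ with $\tau^{kQ}\le2^{-\ell}$. For $|v|\ge kQ$, let $\bar v$ be the word formed by the last $kQ$ letters of $v$. Then $c(v,w)=c(\bar v,w)+O(2^{-\ell})$. Consider the process in which, after the past $v$, the next word is chosen uniformly from $\mathcal A(\bar v)$. It is a finite Markov chain with memory $Q$, so it has an ergodic stationary version. Let $\nu_v$ be the law of the point coded by the future when the past is $v$. The measure $\nu$ is an average of finitely many $\nu_v$.

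Put $\Theta=2^{-(\sigma-4\epsilon)\ell}$. We claim that for every past $v$ and every interval $I$,
\begin{equation}\label{fro}
|I|\le2^{-b_1kj}\quad\Longrightarrow\quad\nu_v(\pi_v^{-1}I)\le\Theta^j .
\end{equation}
This is trivial for $j=0$. Let $j\ge1$, and let $w$ be the next word. For the projection to fall in $I$, the point $c(\bar v,w)$ must lie within $O(2^{-\ell})$ of $I$. This has probability $O(\epsilon^{-1}2^{-(\sigma-3\epsilon)\ell})$, which is at most $\Theta$ for large $k$. Given $w$, the event is by \eqref{rel} and \eqref{lam} of the form $\pi_{vw}^{-1}I'$ with $|I'|\le2^{-b_1k(j-1)}$. So \eqref{fro} follows by induction.

Now let $x\in K$ and $r=r_02^{-b_2kn-1}$. By Lemma \ref{sep}, $K\cap B(x,r)\subset g_u(K)$ for one word $u$ of length $kn$. The probability of $u$ is at most $(2/(\epsilon N^k))^n$. The set $\pi_v(B\cap B(x,r))$ has diameter $O(r)$. So by \eqref{rel}, $\pi_{vu}$ maps $g_u^{-1}(B(x,r))$ into an interval of length $O(r2^{b_1kn})$. Applying \eqref{fro} with $j=(b_2-b_1)n/b_1-O(1)$ gives
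$$
\nu_v(B(x,r))\le C\Big(\frac2{\epsilon N^k}\Big)^n\Theta^{(b_2-b_1)n/b_1},
$$
where $C$ does not depend on $v$, $x$ or $n$. Hence $\nu(B(x,r))=O(r^{d'})$ for all $r$, with
$$
d'=\frac1{b_2k}\Big(k\log N-\log\frac2\epsilon+(\sigma-4\epsilon)\ell\,\frac{b_2-b_1}{b_1}\Big).
$$
For small $\epsilon$ and large $k$ we have $d'>d$.
\end{proof}

\section{\bf General matrices}

Let $\Lambda$ be a repeller. We use two standard facts (see \cite{PU}). First, there are $\rho_0>0$ and $\kappa>1$ such that, for $x\in\Lambda$ and $n\ge1$, the inverse branch of $f^n$ taking $f^nx$ to $x$ is defined on $B(f^nx,\rho_0)$, is $\kappa^{-n}$-Lipschitz, and maps points of $\Lambda$ into $\Lambda$. Second, $f|_\Lambda$ is {\it exact}: every non-empty relatively open set is mapped onto $\Lambda$ by some iterate.

For an ergodic measure $\mu$ on $\Lambda$ with entropy $h$ and Lyapunov exponents $0<\chi_1\le\chi_2$, put
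$$
\dim_L\mu=\min\Big\{\frac h{\chi_1},\,1+\frac{h-\chi_1}{\chi_2}\Big\}.
$$
The subadditive variational principle \cite{CFH} says that $P(s)$ is the supremum over ergodic $\mu$ of $h-s\chi_1$ when $s\le1$, and of $h-\chi_1-(s-1)\chi_2$ when $s\ge1$. Hence
\begin{equation}\label{var}
s_0=\sup_\mu\dim_L\mu .
\end{equation}

The next lemma is a version of the approximation theorem in \cite{CPZ}. We give the proof because we need the estimates on a whole disc.

\begin{lemma}\label{horse}
Let $\mu$ be ergodic with $h>0$, and let $0<\epsilon<\min\{h,\chi_1\}$. There are a smooth chart, a closed disc $B$ in it meeting $\Lambda$, and arbitrarily large integers $T$ with the following property. There are $N\ge2^{(h-\epsilon)T}$ inverse branches of $f^T$ which are contractions of $B$, map $\Lambda\cap B$ into $\Lambda$, and satisfy {\rm (P1)} and {\rm (P2)} with $b_2=(\chi_2+\epsilon)T$. If $\chi_1<\chi_2$, they also satisfy {\rm (P3)} with $b_0=(\chi_1-\epsilon)T$ and $b_1=(\chi_1+\epsilon)T$.
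\end{lemma}

\begin{proof}
Let $(\hat\Lambda,\hat f,\hat\mu)$ be the natural extension, and write $x$ for the base point of $\hat x$. Fix $0<\eta<\min\{\epsilon,\gamma\log\kappa\}/4$, with $\eta<(\chi_2-\chi_1)/4$ if the exponents differ. The Oseledets--Pesin reduction theorem \cite[S.2.10, S.2.12]{KM} gives measurable linear isomorphisms $C(\hat x)$ from $\R^2$ to the tangent plane at $x$, and a measurable function $\ell(\hat x)\ge\|C(\hat x)^{\pm1}\|$ with $\ell\circ\hat f^{\pm1}\le2^\eta\ell$, such that the matrices
$$
A(\hat x)=C(\hat x)^{-1}M(x)\,C(\hat f\hat x)
$$
have the following form. If $\chi_1=\chi_2$, their singular values lie in $[2^{-\chi_1-\eta},2^{-\chi_1+\eta}]$. If $\chi_1<\chi_2$, they are diagonal, with entries $a_1,a_2$ satisfying $2^{-\chi_i-\eta}\le|a_i|\le2^{-\chi_i+\eta}$. In the second case we compose $C$ with a rotation by $\pi/4$, so that
$$
A(\hat x)=\frac12\begin{pmatrix}a_1+a_2&a_1-a_2\\a_1-a_2&a_1+a_2\end{pmatrix}.
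$$
This matrix is positive up to sign, and its entries are bounded away from zero.

By Lusin's theorem and the Brin--Katok formula \cite{BrK}, there are $\rho_1>0$ and a compact set $\Gamma_0$ of positive measure with the following properties. On $\Gamma_0$ the map $C$ is continuous and $\ell\le\ell_0$. For $\hat x\in\Gamma_0$ and all $T\ge T_0$, the Bowen ball $B_T(x,\rho_1)$ has $\mu$-measure at most $2^{-(h-\epsilon/2)T}$.

Take $\hat y$ in the support of $\hat\mu|_{\Gamma_0}$, and a chart centred at $y$ with differential $C(\hat y)$. Let $B$ be a disc about $y$ in this chart, of small diameter $\rho<\min\{\rho_0,\rho_1\}$ on the surface. Let $\Gamma$ be a small neighbourhood of $\hat y$ in $\Gamma_0$, whose base points lie in the concentric disc of half the radius.

By the ergodic theorem, $\hat\mu(\Gamma\cap\hat f^{-T}\Gamma)\ge\hat\mu(\Gamma)^2/2$ for infinitely many $T$. Each $\hat x$ in this set determines an inverse branch $g$ of $f^T$ on $B$ with $g(f^Tx)=x$. For large $T$ it is a contraction of $B$ into its interior. Distinct branches have disjoint images, since $B$ is connected. The set $\Lambda\cap g(B)$ lies in $B_T(x,\rho_1)$, so there are at least $2^{(h-\epsilon)T}$ distinct branches.

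Let $z\in B$, $z_k=f^k(gz)$ and $x_k=f^kx$. For $0\le k\le T$ we have
$$
d(z_k,x_k)\le\rho\kappa^{k-T},\qquad\ell(\hat f^k\hat x)\le\ell_02^{\eta(T-k)}.
$$
Identify the tangent planes at $z_k$ and $x_k$ by parallel transport, and write the factors of $Dg(z)=Df(z_0)^{-1}\cdots Df(z_{T-1})^{-1}$ in the coordinates $C(\hat f^k\hat x)$. The $k$-th factor differs from $A(\hat f^k\hat x)$ by
$$
O\big(\ell_0^2\,2^{2\eta(T-k)}\rho^\gamma\kappa^{\gamma(k-T)}\big)=O(\ell_0^2\rho^\gamma).
$$
At the two ends, the changes between these coordinates and the chart are close to the identity, and we absorb them in the first and last factors. So if $\rho$ and $\Gamma$ are small enough, $Dg(z)$ is a product of $T$ matrices, each as close as we wish to the corresponding $A(\hat f^k\hat x)$, uniformly in $T$.

This gives $\|Dg(z)^{-1}\|\le2^{(\chi_2+2\eta)T}$. If $\chi_1<\chi_2$, we may also assume that each entry of each factor is perturbed by a ratio in $[2^{-\eta},2^\eta]$. By positivity, the entries of $Dg(z)$ are then within a ratio $2^{\pm\eta T}$ of those of the unperturbed product, which are $\frac12(\prod a_1\pm\prod a_2)$. This gives (P3) for large $T$.
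\end{proof}

Non-degeneracy is used only in the next lemma.

\begin{lemma}\label{twist}
Suppose that $\Lambda$ is non-degenerate, and let $g_1,\dots,g_N$ be a positive system given by Lemma \ref{horse}. For $0<\epsilon<b_0$ and all large $k$, there is a twisted positive system on $B$ with at least $N^{2k}-N^k$ maps and parameters $2k(b_0-\epsilon)$, $2k(b_1+\epsilon)$, $2k(b_2+\epsilon)$. Its maps are inverse branches of iterates of $f$ and send $\Lambda\cap B$ into $\Lambda$.
\end{lemma}

\begin{proof}
Let $g=g_1$, with fixed point $p$. By the Perron--Frobenius theorem $p$ is simple, and $F(p)$ is spanned by a positive vector $e$ with $\one^te=1$. Let $\omega=\cdots111$, and write $\xi=\xi_\omega$ and $E=E_\omega$. At $p$ this agrees with the earlier meaning of $E(p)$. For $z\in\Lambda$ define
$$
\cL(z)=\{Df^j(y)E(y):\ j\ge0,\ y\in\Lambda\cap\operatorname{int}B,\ f^jy=z\}.
$$
This set of lines is non-empty by exactness, and $Df(z)\cL(z)\subset\cL(fz)$. By following an inverse branch, each line of $\cL(z)$ extends to a continuous section of $\cL$ near $z$. So $\#\cL$ is lower semicontinuous.

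Suppose that $\cL(p)\subset\{E(p),F(p)\}$. Then $\#\cL\le2$ at all iterated preimages of $p$. These are dense, so $\#\cL\le2$ everywhere. The set where $\#\cL=2$ is open and forward invariant, so by exactness it is empty or all of $\Lambda$. Thus $\cL$ is a continuous invariant field of one or two lines, and $E(p)\in\cL(p)$. This is excluded by hypothesis.

Hence there are $y\in\Lambda\cap\operatorname{int}B$ and $j\ge1$ with $f^jy=p$, such that the inverse branch $\zeta$ of $f^j$ with $\zeta(p)=y$ satisfies
\begin{equation}\label{tw}
D\zeta(p)F(p)\ne E(y),\qquad D\zeta(p)E(p)\ne E(y).
\end{equation}
We have $y\ne p$. Otherwise $D\zeta(p)$ would commute with $Dg(p)$, and so would preserve $E(p)$.

For large $k$ the map $\tilde g=g^k\circ\zeta\circ g^k$ is defined on $B$. Our new system consists of $\tilde g$, of $g^{2k}$, and of all $g_w$ such that $|w|=2k$ and $w$ does not begin with $1^k$. Since $y\ne p$, the sets $\zeta(g^kB)$ and $g^k(B)$ are disjoint for large $k$, so (P1) holds. The bound (P2) is clear, and so is (P3) for the maps other than $\tilde g$.

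By Birkhoff's contraction, the directions of the columns of $Dg^k(z)$ converge to that of $e$. Hence $Dg^k(z)/[Dg^k(z_0)]\to e\,\xi(z)$ uniformly on $B$, and
$$
\frac{D\tilde g(z)}{[Dg^k(z_0)]^2}\longrightarrow\big(\xi(y)D\zeta(p)e\big)\,e\,\xi(z)
$$
uniformly. The scalar factor is non-zero by the first condition in \eqref{tw}. Together with \eqref{rw}, this gives (P3) for $\tilde g$.

Finally, $p$ belongs to the new attractor. The past consisting only of the letter $g^{2k}$ gives the line $E(p)$ at $p$. By \eqref{Eeq}, the same past followed by the letter $\tilde g$ gives the line $Dg(p)^{-k}D\zeta(p)^{-1}E(y)$. This differs from $E(p)$ by the second condition in \eqref{tw}. So the system is twisted.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \cite{FS1}, the upper box dimension of a $C^1$ repeller is at most $s_0$. In view of \eqref{var}, it suffices to show the following. If $\mu$ is ergodic and $0<d<\dim_L\mu$, then some ergodic measure on $\Lambda$ has dimension at least $d$.

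Suppose first that $\chi_1=\chi_2$, so that $\dim_L\mu=h/\chi_2$. Let $\nu$ be the uniform Bernoulli measure on the attractor of the system in Lemma \ref{horse}. By Lemma \ref{sep}, $\nu(B(x,r))=O(r^{(\log N)/b_2})$. For small $\epsilon$ the exponent exceeds $d$.

Suppose next that $\chi_1<\chi_2$. Lemmas \ref{horse} and \ref{twist} give twisted positive systems for which the ratios $\log N:b_0:b_1:b_2$ are as close as we wish to $h':\chi_1:\chi_1:\chi_2$, for some $h'\ge h$. The bound in Theorem \ref{pos} is then as close as we wish to a number at least
$$
\frac1{\chi_2}\Big(h+(\chi_2-\chi_1)\min\Big\{1,\frac h{\chi_1}\Big\}\Big)=\dim_L\mu .
$$
So we again obtain a measure $\nu$ with $\nu(B(x,r))=O(r^d)$.

In both cases the attractor $K$ lies in $\Lambda$, and is a finite disjoint union of pieces $K_i$ with $f^{T_i}(K_i)=K$. The measure $\nu$ is invariant and ergodic for the map equal to $f^{T_i}$ on $K_i$. Therefore the normalization of
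$$
\sum_i\sum_{0\le j<T_i}f^j_*(\nu|_{K_i})
$$
is $f$-invariant and ergodic. As $f$ is locally bi-Lipschitz, its dimension is at least $d$.
\end{proof}

\section{\bf Examples and remarks}

Non-degeneracy can be checked on homoclinic orbits. Let $p$ be a simple point of period $n$, and let $g$ be the inverse branch of $f^n$ fixing $p$. For $y\in\Lambda$ near $p$, choose lines $L_k$ at $g^ky$ tending to $E(p)$. By the usual cone argument, the limit
$$
E(y)=\lim_{k\to\infty}Df^{kn}(g^ky)L_k
$$
exists, does not depend on the $L_k$, and is continuous in $y$ and in $f$ for the $C^1$ topology. If $f^jy=p$, we call $Df^j(y)E(y)$ a {\it homoclinic line} at $p$.

\begin{lemma}\label{crit}
If every simple periodic point $p$ has a homoclinic line different from $E(p)$ and $F(p)$, then $\Lambda$ is non-degenerate.
\end{lemma}

\begin{proof}
Let $\cL$ be a continuous invariant field of one or two lines with $E(p)\in\cL(p)$. Invariance under $Df^n(p)$ gives $\cL(p)\subset\{E(p),F(p)\}$. We may choose $L_k\in\cL(g^ky)$, so $E(y)\in\cL(y)$. Hence every homoclinic line at $p$ lies in $\cL(p)$, a contradiction.
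\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By structural stability \cite{PU}, the points of $\Lambda$ continue to all nearby maps. For a periodic point $p$, let $\mathcal G_p$ be the set of nearby maps for which either the eigenvalues at $p$ are non-real, or $p$ is simple and has a homoclinic line different from $E(p)$ and $F(p)$. This set is open. By Lemma \ref{crit} and Baire's theorem, it suffices to show that it is dense.

After perturbing the derivative at $p$, we may assume that the eigenvalues are non-real or that $p$ is simple. In the second case, exactness gives $y\ne p$ near $p$ with $f^jy=p$. Let $y_*$ be the last point of the forward orbit of $y$ outside the orbit of $p$. Consider the two-sided orbit through $y$ whose past is given by the points $g^ky$. It visits $y_*$ once, and accumulates only on the orbit of $p$. Precompose the map with a small rotation about $y_*$, cut off outside a neighbourhood that contains no other point of this orbit. The orbit and the lines $E(p)$, $F(p)$, $E(y)$ are unchanged, while the homoclinic line moves. So it can be made different from $E(p)$ and $F(p)$.
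\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The graph $\Lambda$ of $W$ in $(\R/\mathbb Z)\times\R$ is a repeller of
$$
f(x,y)=\big(bx,\ (y-\psi(x))/\beta\big)
$$
for the metric $dx^2+\delta^2dy^2$ with $\delta$ small. Every ergodic measure has $\chi_1=-\log\beta$ and $\chi_2=\log b$, and the maximal entropy is $\log b$. So $s_0=2+\log\beta/\log b$ by \eqref{var}. By Theorem \ref{thm1}, it remains to show that $W$ is $C^1$ when $\Lambda$ is degenerate.

Let $\cL$ and $p$ be as in the definition of degeneracy. The vertical line field is invariant and equals $F(p)$ at $p$. The set where $\cL$ contains the vertical line is closed and completely invariant, so it is empty or all of $\Lambda$. Since $E(p)\in\cL(p)\subset\{E(p),F(p)\}$, in either case $\cL$ contains a continuous invariant field of non-vertical lines. Its slope $Y$ is a continuous periodic function with
$$
\beta b\,Y(bx)=Y(x)-\psi'(x).
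$$
Integrating and using $\beta b\ne1$, we get $\int_0^1Y=0$. So $Y=V'$ for a periodic $C^1$ function $V$, and $V(x)-\psi(x)-\beta V(bx)$ is constant. Adding a constant to $V$, we may assume that it vanishes. Then $V=W$.
\end{proof}

\noindent{\bf Example 4.2.} Let $K$ be the attractor of a twisted positive system with positive Jacobians. It is a repeller of the map equal to $g_i^{-1}$ on $g_i(B)$. In the coding, $M$ is a H\"older continuous function with values in the positive matrices, as in \cite[Theorem 1.1]{FL}. Every periodic point $p$ is simple. If its coding has period word $u$, its homoclinic lines are the lines $E_{\cdots uuw}(p)$, and none of them is the positive line $F(p)$. If they all equal $E(p)$, then by continuity $E_\omega(p)$ is independent of $\omega$. By \eqref{Eeq} the same holds on the dense set of points $g_w(p)$, contrary to twisting. So $\dim_HK=s_0$ by Lemma \ref{crit}. When $s_0\le1$, this is the zero of the function $P(q)$ of \cite{FL}.

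\medskip

\noindent{\bf Example 4.3.} Let $K$ be a planar self-affine set with disjoint pieces, whose linear parts $A_i$ preserve no finite set of lines. The homoclinic lines at a simple periodic point $p$ are the lines $A_w^{-1}E(p)$, and there are infinitely many of them. So $K$ is non-degenerate. We recover the dimension formula of \cite{BHR} for sets with the strong separation condition.

\medskip

Some questions are left open. We do not prove that the supremum in Theorem \ref{thm1} is attained; in Example 4.2 with $s_0\le1$, the natural candidate is the Gibbs measure $\mu_{s_0}$ of \cite{FL}. For degenerate repellers \eqref{main} can fail, and we do not know whether the Hausdorff dimension is always approximated by ergodic measures. Any planar counterexample to that principle with a $C^{1+\gamma}$ mixing repeller must be degenerate. Finally, the H\"older continuity of $Df$ is used in Lemmas \ref{dist} and \ref{horse}, and we do not know whether Theorem \ref{thm1} holds for $C^1$ maps.

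\end{document}
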